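# Saari's conjecture for four bodies in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a solution of the planar Newtonian four-body problem with constant moment of inertia is a relative equilibrium, for every choice of positive masses. First, a hypothetical counterexample is expanded at complex infinity in a renormalized time. It is then shown that its algebraic closure is a curve, and that at each end of this curve the system splits into two circular binaries. Finally, certain affine functions of the mutual distances are found to have more zeros than poles. The proof needs no computer.

## 1 Introduction

We consider $N$ point masses $m_i>0$ with positions $q_i\in\mathbb R^2$, moving according to Newton's equations
$$m_i\ddot q_i=\sum_{j\ne i}\frac{m_im_j}{r_{ij}^3}(q_j-q_i),\qquad r_{ij}=\|q_i-q_j\|,\tag{1}$$
with the centre of mass at the origin. The moment of inertia and the potential are $I=\sum m_i\|q_i\|^2$ and $U=\sum_{i<j}m_im_j/r_{ij}$. A *relative equilibrium* is a solution that rotates uniformly as a rigid body, and $I$ is constant along it. In 1970, Saari [11] conjectured that there is no other solution with constant $I$.

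For three bodies in the plane, the conjecture was proved by McCord [5] for equal masses, and by Moeckel [7] for arbitrary masses with computer assistance. Moeckel later treated three bodies in any dimension [8]. The collinear case is due to Diacu, Pérez-Chavela and Santoprete [4], and Zhou [12] has settled the analogue for the planar circular restricted problem. Positivity of the masses matters: Roberts [9] found a five-body counterexample with one negative mass. For four bodies, Mitra and Cao [6] have recently given a computer-assisted proof in the planar case with four *equal* masses.

Our contribution is a proof for four bodies in the plane with arbitrary positive masses. It does not use the results of [6, 7].

Several ingredients come from earlier work. Moeckel [7] reduced the conjecture to the exclusion of Puiseux series solutions. Isotropic coordinates, diagrams of dominant forces, and the search for polynomials in the distances that have no poles are the tools of Albouy and Kaloshin [1] for central configurations. Mitra and Cao [6] study the complex closure of the orbit, and already exploit the inequality in (3) below, uncancelled square-root singularities, and sums of opposite sides. Bounding the radius of convergence by an inertial and a gravitational rate, and measuring time in that unit, is the technique of Antoñana, Chartier, Makazaga and Murua [2]. We need a non-Archimedean form of it.

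Section 2 states the main results and deduces the conjecture from a classification of the ends of a counterexample. Section 3 contains the remaining proofs, and Section 4 some concluding remarks.

## 2 Main results

**Theorem 1.** *For any four positive masses, a collision-free solution of (1) along which $I$ is constant is a relative equilibrium.*

Let $z_i\in\mathbb C$ represent $q_i$, let $w_i$ be its conjugate, and put $z_{ij}=z_i-z_j$, $w_{ij}=w_i-w_j$ and $u_{ij}=m_im_j/r_{ij}$. Then (1) reads
$$m_iz_i''=-\sum_{j\neq i}\frac{u_{ij}}{w_{ij}},\qquad m_iw_i''=-\sum_{j\ne i}\frac{u_{ij}}{z_{ij}},\qquad r_{ij}^2=z_{ij}w_{ij}.\tag{2}$$
These equations make sense in any differential field containing $\mathbb C$. With $\langle \mathbf a,\mathbf b\rangle=\sum m_ia_ib_i$ and $M=\sum m_i$, we have $I=\langle\mathbf z,\mathbf w\rangle=M^{-1}\sum m_im_jr_{ij}^2$. If $K=\langle\mathbf z',\mathbf w'\rangle$, then $K-2U$ is constant and $I''=2K-2U$. A counterexample to Theorem 1 thus has a nonconstant distance and satisfies
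$$I=I_0,\qquad K=U=U_0,\qquad\langle\mathbf z',\mathbf w\rangle=ic=-\langle\mathbf z,\mathbf w'\rangle,\qquad c^2<I_0U_0,\tag{3}$$
with $I_0,U_0>0$ and $c$ real. The inequality is that of Cauchy–Schwarz, where equality would mean uniform rotation.

### 2.1 Expansions at infinity in renormalized time

For an algebraically closed field $k\supset\mathbb C$, let $\mathbb F=k((\tau))((\varepsilon))$. If $f=\bar f\varepsilon^n+\cdots$ with $\bar f\neq0$, put $|f|=e^{-n}$. A bar always denotes this leading coefficient, and a prime on a coefficient denotes $\partial_\tau$. We write $f\prec g$, $f\preceq g$, $f\asymp g$ for $|f|<|g|$, $|f|\le|g|$, $|f|=|g|$. Also, $f\sim g$ means $f-g\prec g$, and $f\to a$ means $f-a\prec1$.

Let $R$ and $\rho$ be a largest and a smallest $r_{ij}$, and let $Z,W$ be a largest $z_{ij}$ and a largest $w_{ij}$. Some pair attains both $|Z|$ and $|W|$, so $R^2\asymp ZW$. Let $\hat{\mathbf z},\hat{\mathbf w}$ be the coefficients of $\mathbf z,\mathbf w$ at the levels of $Z,W$. We call the solution *straight* if $\hat{\mathbf z}=f(\tau)\zeta$ and $\hat{\mathbf w}=g(\tau)\eta$ with constant vectors $\zeta,\eta$. In that case we put $h=fg$.

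**Proposition 1.** *Consider a solution of (2) in a differential field with algebraically closed field of constants $k_0\supset\mathbb C$. Assume that $U$ is a nonzero constant and that some distance is not constant. Let $L=k_0(z_iw_j,r_{ij})$ have transcendence degree $d$.*

*There is a nonempty finite set of absolute values on $L$, called* ends*, which for $d=1$ are all the poles of the distances. Each end is induced by a solution in some $\mathbb F$, with $d/dt=\delta\,\partial_\tau$, that satisfies all rotation-invariant algebraic relations of the given solution and has the following properties.*

*(a) $\rho\preceq1\prec R$ and $\delta\succeq\rho^{-3/2}$.*

*(b) For $0\ne F\in L$, the coefficient $\bar F$ is algebraic over $k(\hat{\mathbf z},\hat{\mathbf w})$.*

*(c) If the solution is straight, then $\delta\asymp\rho^{-3/2}$, and $\bar F$ is a constant multiple of $h^\gamma$ whenever $F\in L$ and $|F|=|R|^{2\gamma}$. If moreover $\zeta,\eta$ can be chosen over $k_0$, then $d=1$.*

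### 2.2 The ends of a counterexample

For a partition $12|34$ of the bodies, write $r,u$ for $r_{12},u_{12}$ and $\tilde r,\tilde u$ for $r_{34},u_{34}$. The other four sides are the *cross sides*, and $\Phi$ is the sum of their potentials. Limits carry a superscript $0$, and $\Delta u=u-u^0$. Put
$$\Lambda_{ij}=\frac{m_im_j}{(m_i+m_j)^{1/3}},\qquad\mathcal N(\Lambda,\tilde\Lambda)=(\Lambda+2^{1/3}\tilde\Lambda)^2(\Lambda+2^{-2/3}\tilde\Lambda).$$

**Theorem 2.** *For a counterexample to Theorem 1, $d=1$. At each end there is a partition, say $12|34$, such that $r,\tilde r\asymp1$ and all cross distances are $\asymp R$. Up to exchanging the two pairs, the end has one of three types.*

*(I) $c^2U_0=(\Lambda_{12}+\Lambda_{34})^3$, and $m_1\ne m_2$ or $m_3\ne m_4$. Put $\theta=1$.*

*(II) $c^2U_0=\mathcal N(\Lambda_{12},\Lambda_{34})$. Moreover $r_{j3}\sim\pm r_{j4}$ for $j=1,2$, $\;m_1r_{13}^2\sim-m_2r_{23}^2$, $\;\Delta u=-2\Phi+o(1/R)$ and $\Delta\tilde u=\Phi+o(1/R)$. Put $\theta=1/2$, and call $12$ the fast pair.*

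*(III) $m_1=m_2$, $m_3=m_4$, and $r_{13}+r_{24}\preceq1$, $r_{14}+r_{23}\preceq1$. If $r_{13}+r_{24}\asymp1$, then $r^3/m_1\sim\tilde r^3/m_3$.*

*In types I and II, $\tilde u^0/u^0=\theta^{2/3}\Lambda_{34}/\Lambda_{12}$, the limits of $r_{13}/r_{24}$ and $r_{14}/r_{23}$ are not real, and*
$$\ell:=u^0\Big(\frac r{r^0}-1\Big)+\frac{\tilde u^0}{\theta}\Big(\frac{\tilde r}{\tilde r^0}-1\Big)\preceq R^{-3}.\tag{4}$$

**Proposition 2.** *If $m_1=m_2=xm_3=xm_4$ with $1\le x\le1.03$, there is no end of type II with fast pair $12$.*

### 2.3 Counting zeros and poles

**Proof of Theorem 1.** For a counterexample, $L$ is the function field of a compact Riemann surface. Weight each end by the order of the pole of $R$. Let $n$ be the total weight, and $n_P$ the weight of the ends with partition $P$. At least two partitions occur. Otherwise $r$ and $\tilde r$ would have no poles, so $u+\tilde u\equiv U_0$, which is false on the real orbit.

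*Step 1: the masses are equal in pairs.* We may assume that no end has type III. Each function $\ell$ then has a pole at the ends of the other partitions, so $\ell\ne0$. By (4), the ends that share a given $\ell$ have weight at most $(n-n_P)/3$.

We have $\mathcal N(\Lambda,\tilde\Lambda)=\Lambda^3+3.1498\ldots\Lambda^2\tilde\Lambda+3.1748\ldots\Lambda\tilde\Lambda^2+\tilde\Lambda^3$. Hence $(\Lambda+\tilde\Lambda)^3$, $\mathcal N(\Lambda,\tilde\Lambda)$ and $\mathcal N(\tilde\Lambda,\Lambda)$ are distinct, except that the last two agree when $\Lambda=\tilde\Lambda$. So a partition either carries at most one function $\ell$ and has $n_P\le n/4$, or carries two and has $\Lambda=\tilde\Lambda$ and $n_P\le2n/5$.

Since $\frac25+\frac14+\frac14<1$, two partitions carry two functions each. They give the same value $c^2U_0$, so, say, $\Lambda_{13}=\Lambda_{24}=\Lambda_{14}=\Lambda_{23}$.

From now on we therefore have $m_1=m_2=a$ and $m_3=m_4=b$.

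*Step 2: $a=b$.* By Proposition 2, all ends have type III. The three sums of opposite sides have no poles, so they are positive constants. At an end we get $r^3\sim\tilde r^3$, and hence $U_0(r+\tilde r)=2+r^0/\tilde r^0+\tilde r^0/r^0\in\{1,4\}$ for unit masses. On the real orbit, however, $U_0(r+\tilde r)>4$.

*Step 3: $a\ne b$, and $13|24$ or $14|23$ has an end of type II.* Then all ends of these two partitions have type II, with the same limits $r^0,\tilde r^0$.

Suppose that $12|34$ also had an end of type II, with ratio $x$ of fast to slow mass. Then $\mathcal N(x^{5/3},1)/2=\mathcal N(1,1)x^3/(1+x)$. The weighted mean inequality gives $\mathcal N(\Lambda,1)\ge\mathcal N(1,1)\Lambda^{\kappa}$ with $1.49849<\kappa<1.49851$. Hence $\cosh(\frac12\log x)\le x^{\gamma}$ with $0<\gamma<0.00251$. This forces $1\le x\le1.03$, against Proposition 2. So $12|34$ has only ends of type III.

The product $(r_{13}+r_{24}-r^0-\tilde r^0)(r_{14}+r_{23}-r^0-\tilde r^0)$ now has no poles, so it is a real constant. We evaluate it at an end with fast pair $13$, say. There $r_{23}\sim i\lambda r_{14}$ with $\lambda^2=a/b$, and the first factor is $\Phi\,(2r^2-\tilde r^2)/ab+o(1/R)$, where $\tilde r^2\sim2^{4/3}r^2$. The value is thus a nonzero real multiple of
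$$\big(a(b\pm a)-i\lambda^{-1}b(a\pm b)\big)(1+i\lambda).$$
It is real only if $a^2(b\pm a)=b^2(a\pm b)$. For $a\ne b$ this fails for all four choices of signs.

*Step 4: $a\neq b$, and $13|24$, $14|23$ have only ends of type I.* There is at least one such end. Let $\ell$ be the function (4) of the type II ends of $12|34$, or $\ell=1$ if there are none. The function
$$\ell\cdot(r_{13}+r_{24}-4ab/U_0)(r_{14}+r_{23}-4ab/U_0)$$
is bounded at the ends of type III and vanishes at all others, so it is zero. But $\ell\ne0$, and the other two factors are positive on the real orbit. ∎

## 3 Proofs of main results

Auxiliary letters are local to each argument. We say that a side *forces* $z_e$ if its contribution to $z_e''$ in (2) is $\succeq\delta^2z_e$, and likewise for $w_e$. When $\delta\asymp1$ we take $\delta=1$.

### 3.1 The renormalized time

**Proof of Proposition 1.** By Noether normalization, there are linear combinations $x_1,\dots,x_d$ of the $z_iw_j$ such that each $z_iw_j$ satisfies an equation $y^n+\sum a_l(x)y^{n-l}=0$ with $\deg a_l\le l$. The ends are the extensions to $L$ of the absolute value $e^{\deg}$ on $k_0(x)$. They satisfy $x_l\asymp R^2\succ1$. As the residue characteristic is zero, the bound $\partial F/\partial x_l\preceq F/x_l$ extends from $k_0(x)$ to $L$. Since $U\ne0$, we have $\rho\preceq1$.

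Choose a largest product $H=z_aw_b$. The relations over $L$ among the $z_i'/z_a$ and $z_aw_j'$ define an affine variety. Take a point of it, algebraic over $L$, that minimizes
$$|\delta|=\max\big(|\mathbf z'|/|\mathbf z|,\ |\mathbf w'|/|\mathbf w|,\ |\rho|^{-3/2}\big).$$
The minimum exists because, on each coordinate stratum, the valuations of the points are the rational points of finitely many closed rational polyhedra [3]. A finite extension of $L$ containing this point and an element $\delta$ of this size embeds in some $k((\varepsilon))$.

Solve (2) in powers of $\tau=\delta t$, with this initial condition and $z_a=1$. By the chain rule, (2) and induction on $n$, the initial derivatives satisfy
$$\mathbf z^{(n)}\preceq\delta^n\mathbf z,\qquad\mathbf w^{(n)}\preceq\delta^n\mathbf w,\qquad F^{(n)}\preceq\delta^nF\quad(F\in L).$$
So the solution lies in $\mathbb F$, and $L$ embeds isometrically. The residue field of $L$ is algebraic over the field generated by the residues of the $x_l/H$. Applying this to units $F^n/H^m$ gives (b), and all of (c) except $\delta\asymp\rho^{-3/2}$.

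Suppose that the solution is straight and $\delta\succ\rho^{-3/2}$. Then $f,g$ are affine and not both constant, and $|\delta|=|H|^\gamma$ with $\gamma>0$. Refine $|\cdot|$ by a valuation of the leading coefficients that extends the degree in $\tau$. On $L$ this gives an equivalent valuation, by the formula for $\bar F$. But $f'/f$ and $g'/g$ have negative degree, while $h^\gamma$ has positive degree. So in the refined valuation, $|\mathbf z'|/|\mathbf z|$ and $|\mathbf w'|/|\mathbf w|$ are smaller than $|H|^\gamma$. By model completeness of algebraically closed valued fields [10], some point algebraic over $L$ has the same property. This contradicts minimality. ∎

We say that $F$ has *frequency* $\Omega$ if $F'/F\to i\Omega$.

**Lemma 1.** *Assume (3) and $d=1$. Then the rotation-invariant functions of positions and velocities are Laurent series in a local parameter $\sigma$.*

*If $\sigma'/\sigma\succ1$, they are Puiseux series in a variable $t\prec1$ with $t'=1$. If $\delta=1$ and $h=e^{i\kappa\tau}$ with $\kappa\neq0$, they are Puiseux series in a variable $s\asymp1/R$ with $s'=-i\kappa s/2$.*

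**Proof.** The nonzero Gram determinant $I_0U_0-c^2=\langle\mathbf z\wedge\mathbf z',\mathbf w\wedge\mathbf w'\rangle$ is $x_1'^2$ times an element of $L$. So $x_1'$ is algebraic over $L$, and so is $z_a'/z_a$, because $\langle\mathbf z',\mathbf w\rangle=ic$. The rest is the normal form of a formal vector field in one variable. ∎

**Lemma 2.** *Let $u$ be a constant multiple of $(zw)^{-1/2}$, and suppose that*
$$\mu z''=(2\chi-u)/w,\qquad\mu w''=(2\psi-u)/z,\qquad\psi,\chi\prec u\asymp\delta^2zw.$$
*If $\bar z\bar w$ is constant, then $\bar z\propto e^{i\omega\tau}$ with $\omega\ne0$. If also $\delta=1$ and $D=d/dt$, then*
$$(D^2+\omega^2)Du=-\omega^2\big[(D+2i\omega)\psi+(D-2i\omega)\chi\big]+o(|u'|+|\psi|+|\chi|).\tag{5}$$
*In particular, if the leading terms have frequency $\Omega$, then at that level*
$$\Omega(\omega^2-\Omega^2)\Delta u=-\omega^2\big[(\Omega+2\omega)\psi+(\Omega-2\omega)\chi\big].\tag{6}$$

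**Proof.** Two solutions of $y''=-\omega^2y$ with constant nonzero product are opposite exponentials. For $J=\mu zw$ we have $J'''=2u'+4(\psi z'/z+\chi w'/w)+2(\psi+\chi)'$. Now use $J'=-2Ju'/u$ and $u\sim\omega^2J$. ∎

For a perturbing potential $\Phi$, one has $\psi=z\partial_z\Phi$ and $\chi=w\partial_w\Phi$.

We now begin the proof of Theorem 2. In Sections 3.2–3.4 we treat in parallel the case $N=3$ of Proposition 1, where $I$ need not be constant. A side $e$ is *long* if $r_e\asymp R$, and *short* otherwise.

### 3.2 The inertial rate does not dominate

Suppose that $\delta\succ\rho^{-3/2}$. Then $\hat{\mathbf z},\hat{\mathbf w}$ are affine in $\tau$. By (c) and symmetry, we may assume that $\hat{\mathbf z}$ spans a plane.

Let $N=3$. Since $I'^2-4(K-U)I$ and the angular momentum are constant, $\langle\hat{\mathbf z}',\hat{\mathbf w}\rangle=\langle\hat{\mathbf z},\hat{\mathbf w}'\rangle=0$. So $\hat{\mathbf w}=\eta$ is constant and $\hat{\mathbf z}'\perp\eta$. All $z_e\asymp Z$, so there is exactly one short side, say $12$, with $\eta_1=\eta_2$. Then $\hat z_{12}'\ne0$ and $\bar w_{12}$ is affine. This contradicts $u_{12}\to U_0$.

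Let $N=4$. By (3), $\hat{\mathbf w}=g(\tau)\eta$ and $\hat{\mathbf z}$ spans $\eta^\perp$. All $z_e\asymp Z$, except in the *special case* $\eta_1=\eta_2=0$ (up to relabelling). There the only small differences are $z_{34}\prec Z$ and $w_{12}\prec W$.

So if two sides $e,f$ meet or coincide, then $z_e\asymp Z$ or $w_f\asymp W$, whence $u_e,u_f\prec\delta^2z_ew_f$. Therefore all $\bar z_e,\bar w_e$ are affine, and the force along $f$ changes $u_e$ by an amount $\prec\min(u_e,u_f)$.

Let $a_e,b_e,b\in\mathbb P^1$ be the roots of $\bar z_e,\bar w_e,g$. Call $e$ *odd* at $\tau_0$ if exactly one of $a_e,b_e$ equals $\tau_0$. We claim:

(∗) *The leading coefficients of the largest $u_e$ that are odd at $\tau_0$ sum to zero.*

Let $E$ be generated over $k(\tau)$ by the $\bar r_f$ of the sides that are not odd. By the preceding estimate and induction, the coefficients of these $u_f$, down to the level in question, are obtained from $E$ by field operations and integrations. Integration creates no new algebraic elements. As $U$ is constant, the sum in (∗) lies in $E$. It also changes sign around $\tau_0$, so it vanishes.

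Some side is short, so we may assume $\eta_1=\eta_2$. If $\eta_1=\eta_2=\eta_3$, the six roots $a_e$ are distinct, while the $b_e$ take at most four values. Some side is then the only odd one at its root, against (∗).

Otherwise, two long sides with the same root $a_e$ never cancel, because $\bar r_e^2/\bar r_f^2<0$. Up to symmetry there are three possibilities.

- For sides $13,24$ we get $m_1\eta_1+m_3\eta_3=0=m_2\eta_2+m_4\eta_4$. So $\eta_{13}/\eta_{24}>0$ and $m_1\hat z_{13}+m_2\hat z_{24}=0$.
- For sides $13,23$ we get $\eta_4=0$, so $m_1\hat z_{13}+m_2\hat z_{23}=0$.
- For sides $13,14$ we are in the special case, where $\hat z_{13}=\hat z_{14}$ and $\eta_3/\eta_4<0$.

No third long side shares such a root. Hence, at each root $a_e\ne b$ of a long side, some short side is odd. The long sides have at least two distinct roots, so this does happen.

By (∗), the sides $12$ and $34$ are then both short and are odd at the same two points. If $\eta_3=\eta_4$, these points are $a_{12}$ and $a_{34}$, and neither is a root $a_e$ of a long side. In the special case they include $a_{12}$ and $b$, and they must also include $a_{13}$ and $a_{23}$. But $a_{12},a_{13},a_{23}$ are distinct. Both cases are contradictory.

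Thus $\delta\asymp\rho^{-3/2}$. Let $\Gamma$ be the graph of the sides with $r_e\asymp\rho$. Only these sides enter the equations for $\hat{\mathbf z}$ and $\hat{\mathbf w}$.

### 3.3 The graph $\Gamma$ is not a single side

Let $\Gamma=\{12\}$. Then $\delta=1$ and $\bar r_{12}$ is constant. Below, $j\in\{1,2\}$ and $k>2$. Put
$$a_1=\frac{m_2}{m_1+m_2},\qquad a_2=-\frac{m_1}{m_1+m_2},$$
and note that $m_1a_1^{-1/2}\pm m_2a_2^{-1/2}\ne0$.

Suppose that $z_{12}\prec Z$ and $w_{12}\prec W$. Then $\hat{\mathbf z},\hat{\mathbf w}$ are affine, so by (b) neither $\bar z_{12}$ nor $\bar w_{12}$ solves $y''=-\omega^2y$. Both must be forced by cross sides. This requires some $w_{jk}\prec w_{12}$ and some $z_{j'k'}\prec z_{12}$. If $k=k'$, then $r_{jk}\prec\rho$. If $k\ne k'$, then $34$ is the only long side, against $I=I_0$.

So we may assume $z_{12}\asymp Z$. Then $\hat z_{12}$ oscillates, whereas each $\hat z_k$ minus the centre of the pair is an affine function $l_k$. Hence all $z_{jk}\asymp Z$. By Lemma 2, $\hat z_{jk}=a_jE-l_k$ with $E=e^{i\omega\tau}$, and $\chi\prec\max u_{jk}$.

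*Case 1: $N=3$, or $z_{34}\asymp Z$, or all $w_{jk}\succeq w_{34}$.* Then $y_k=\bar w_{jk}$ is affine, and the cross forces change $u_{34}$ by less than $\max u_{jk}$. Down to that level, the coefficients of $u_{34}$ lie in the closure $\mathcal E$ of $k(\tau)$ under integration and algebraic extension. The exponential $E$ is transcendental over $\mathcal E$.

So (5), with $u_{12}=U_0-\Phi-u_{34}$, first gives $u_{12}'\preceq\max u_{jk}$. For the coefficients $\Phi_*,\psi_*$ at that level, it then gives
$$(D^2+\omega^2)D\Phi_*-\omega^2(D+2i\omega)\psi_*\in\mathcal E .$$
Expand $\Phi_*=\sum\phi_n(\tau)E^{-n}$ over $n=\frac12,\frac32,\dots$, and note that $\psi_*=E\partial_E\Phi_*$. Each algebraic function $\phi_n$ solves a homogeneous equation with constant coefficients whose constant term is $i\omega^3n(n^2-n+1)\ne0$. Hence $\Phi_*=0$.

The terms $m_jm_k((a_jE-l_k)y_k)^{-1/2}$ must therefore cancel. This requires $N=4$, all $w_{jk}\asymp W$, and one of the following.

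- $l_4=\pm l_3\ne0$ and $y_4=\pm(m_4/m_3)^2y_3$, with the same sign. The leading term of $I$ is then proportional to
$$(m_1+m_2)(m_3l_3y_3+m_4l_4y_4)+m_3m_4(l_3-l_4)(y_3-y_4)\neq0,$$
against $I=I_0$.
- $l_3=l_4=0$ and $y_3/y_4$ is constant. The solution is straight. The difference $z_{34}\succ1/W$ is unforced, so $\bar z_{34}\propto Eh^\gamma$ is affine. Hence $\gamma=-1$ and $z_{34}\asymp1/W$, a contradiction.

*Case 2: $z_{34}\prec Z$ and, say, $w_{13}\prec w_{34}$.* Then $I=I_0$ gives $l_3=l_4=0$, and the solution is straight with $h=Eg$. Put $x=z_{34}$ and $y=w_{13}$. By (c), $\bar x\propto h^\gamma/g$ and $\bar y\propto h^{\gamma'}/E$ with $0<\gamma,\gamma'<1$. Neither is affine, so both are forced:
$$\Phi\sim m_3x''y,\qquad u_{34}\sim m_3xy''.$$
This gives $\gamma=\gamma'=2/5$. Then $\bar x''/\bar x$ is constant, so $g$ is constant. Thus $u_{34}\sim\frac94\Phi$, and $\Phi$ has frequency $-\omega/5$. Now (6) gives $\Delta u_{12}\sim-\frac{75}{16}\Phi$, whereas $U=U_0$ requires $-\frac{13}4\Phi$.

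### 3.4 Adjacent sides, and three bodies

Suppose that $\Gamma$ spans exactly the bodies $1,2,3$ and contains $12,13$ with $z_{12}\succ z_{13}$. Side $12$ contributes to $z_{13}''$ a term $\succ\delta^2z_{13}$. Only a side $j4$ with $z_{j4}\succ z_{12}$ can cancel it. Symmetrically, $w_{j4}\succ w_{13}$. But then $u_{j4}/w_{j4}\prec u_{12}/w_{12}$, and there is no cancellation. Hence $\Gamma$ is a triangle whose three $z_e$ are comparable, as are its three $w_e$.

For $N=3$ this contradicts $\rho\prec R$. This proves part (i) of the next lemma.

**Lemma 3.** *Consider a three-body solution of (2) over any $k_0$.*

*(i) If $U$ is a nonzero constant, the distances are constant.*

*(ii) If $U=K=0$, the directions of $\mathbf z,\mathbf w$ are constant and are defined over $\mathbb C$.*

**Proof of (ii).** The quantities $\langle\mathbf z',\mathbf w\rangle$, $\langle\mathbf z,\mathbf w'\rangle$ and $I'$ are constant. So is the product of the Wronskians $\Delta_z=z_{13}^2x'$ and $\Delta_w=w_{12}^2y'$, where $x=z_{12}/z_{13}$ and $y=w_{13}/w_{12}$.

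If the shape varies, it describes a curve in $U=0$. Take a place of this curve where, say, $u_{23}\prec u_{12}\asymp u_{13}$ and $x\asymp y\prec1$. Extend it to the field of the solution, with $I\asymp1$ if $I$ is transcendental over $k_0(x)$. Then $I\asymp z_{13}w_{12}$ and $x'\asymp y'\asymp1/I$. Also $z_{13}'/z_{13}$ and $w_{12}'/w_{12}$ are $\preceq1/I$.

Hence $(\log\Delta_z/\Delta_w)'\preceq1/(xI)$. By (2), this derivative equals $2\Delta_z'/\Delta_z\asymp I(xI)^{-3/2}$. So $I\preceq x$. Then $I$ is algebraic over $k_0(x)$ and $I'/I\asymp x'/x$. This gives $I'\asymp1/x\succ1$, a contradiction.

Thus the shape is constant, and $\mathbf z''=-\lambda\mathbf z$, $\mathbf w''=-\lambda'\mathbf w$ with $\lambda I=\lambda'I=0$. Either $I=0$, or $\mathbf z$ and $\mathbf w$ lie in the one-dimensional kernel of the force matrix. Together with $U=0$, each alternative leaves finitely many shapes. ∎

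From now on $N=4$. Suppose that $\Gamma$ is connected and spans all four bodies. Let $\Gamma_z$ and $\Gamma_w$ consist of its sides with $z_e\asymp Z$ and with $w_e\asymp W$. They are nonempty and disjoint. The endpoints of a side of $\Gamma\setminus\Gamma_w$ have the same $\hat w$, and a body that meets exactly one side of $\Gamma_w$ has $\hat w''\ne0$. The same holds for $z$.

So $\Gamma_z$ does not connect all four bodies. If it connected $1,2,3$, one of them would meet exactly one side of $\Gamma_w$ and another none, although their $\hat w$ agree. Hence $\Gamma_z$ is a matching. By connectedness it has two sides, and so has $\Gamma_w$. After relabelling, $\Gamma_z=\{12,34\}$ and $\Gamma_w=\{14,23\}$. We call this the *alternating cycle*.

The remaining graphs are a triangle and two disjoint sides. In both cases let $(X,Y)$ be the difference of the centres of the two clusters, and $\mu$ its reduced mass. The inner coordinates $\mathbf z_{\rm in},\mathbf w_{\rm in}$ each have two dimensions. Summing over the cross sides,
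$$\mu X''=-\sum u_e/w_e,\qquad\mu Y''=-\sum u_e/z_e.\tag{7}$$
With $c_+=\langle\mathbf z_{\rm in}',\mathbf w_{\rm in}\rangle$ and $c_-=\langle\mathbf z_{\rm in},\mathbf w_{\rm in}'\rangle$, (3) becomes
$$I_{\rm in}=I_0-\mu XY,\quad K_{\rm in}=U_0-\mu X'Y',\quad c_+=ic-\mu X'Y,\quad c_-=-ic-\mu XY'.\tag{8}$$
In particular $XY\preceq1$, and by symmetry we assume $X\prec Z$. For a triangle this gives $\mathbf z_{\rm in}\asymp Z$ and $\mathbf w_{\rm in}\prec Y\asymp W$. We call the end *regular* if $z_e\asymp Z$ for all cross sides, and *singular* otherwise.

### 3.5 Two Kepler pairs

Let $\Gamma=\{12,34\}$. Write $(z,w)=(z_{12},w_{12})$ and $(\tilde z,\tilde w)=(z_{34},w_{34})$, with $z\asymp Z$. Define $a_3,a_4$ like $a_1,a_2$, so that
$$z_{jk}=X+a_jz-a_k\tilde z,\qquad w_{jk}=Y+a_jw-a_k\tilde w.$$

At a singular end, $z$ and $\tilde z$ have proportional leading terms. So $(\tilde r/r)^3$ has a positive limit, $u$ and $\tilde u$ do not cancel, and $\rho\asymp1$. This case is treated in Section 3.7.

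At a regular end, a cross side could force only $\tilde z$, and only if $w_{jk}\prec\tilde w$. That would give $\tilde w\asymp W$ and $\hat w_j=\hat w_k$, although $\hat w_j''=0\ne\hat w_k''$. So both pairs are Keplerian at leading order.

After scaling, $v=1/\bar r$ satisfies $v'^2=v^4(C_0+2(m_1+m_2)v+C_1v^2)$, and $\tilde v$ satisfies the analogous equation. Also $\tilde v=a+bv$ with $b<0$. If $v$ were not constant, comparison would give $a=0$ and $m_1+m_2=b^3(m_3+m_4)$, which is impossible.

So Lemma 2 applies to both pairs, with frequencies $\omega,\tilde\omega$, and all cross sides are long. Since $\Delta u+\Delta\tilde u+\Phi=0$, (6) shows that $\Delta u$ can exceed $\Phi$ and the forcing terms only at a frequency with $\Omega^2=\omega^2=\tilde\omega^2$.

The case $\tilde z\asymp Z$ with $\tilde\omega=\omega$ has $\rho\asymp1$, and is also left to Section 3.7. Three cases remain.

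**Case A: $\tilde z\asymp Z$ with $\tilde\omega\ne\omega$, or $\tilde w\asymp Y\asymp W$.** Embed the finitely many constants involved in $\mathbb C$. The function $\hat z_{13}$, respectively $\hat w_{13}$, has infinitely many simple zeros $\tau_0$. At most one other cross side vanishes at all but finitely many of them, and the ratio of the two squared distances is negative. So the coefficient of $\Phi$ at level $1/R$ is unbounded near such a $\tau_0$.

The forcing there is $O(|\tau-\tau_0|^{-3/2})$, and the coefficients of the two pairs above the level of the forcing are entire. Two integrations show that the coefficients of $u,\tilde u$ at level $1/R$ are bounded. This contradicts $U=U_0$.

**Case B: $\tilde w\asymp W\succ Y$.** The solution is straight, with $d=1$ and $h=e^{i(\omega-\tilde\omega)\tau}$. If $\tilde\omega=\omega$, then $\rho\asymp1$, and by (c) $X$ and $Y$ have frequencies $\omega$ and $-\omega$. Then (8) gives $c^2=I_0U_0$, against (3).

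Otherwise (c), applied to $r$, gives $\rho\asymp1$. Measure frequencies so that $\omega=\lambda$ and $\tilde\omega=\lambda-1$. The term of $\Phi$ at level $1/R$ is $\Phi_0\propto z^{-1/2}\tilde w^{-1/2}$, with frequency $-\frac12$, and $\Delta u,\Delta\tilde u\preceq1/R$. By (6),
$$(4\lambda^2-1)\Delta u=-2\lambda^2(4\lambda-1)\Phi_0,$$
and the same holds for $\Delta\tilde u$ with $1-\lambda$ in place of $\lambda$. If $\Phi_0\neq0$, then $\lambda\ne\pm\frac12,\frac32$ and
$$\Delta u+\Delta\tilde u+\Phi\sim-\frac{3\Phi_0}{(1+2\lambda)(3-2\lambda)}\ne0.$$
So $\Phi_0=0$. This means $m_1=m_2$, $m_3=m_4$, $r_{13}\sim-r_{24}$ and $r_{14}\sim-r_{23}$. Then $\Phi$ is odd in $(X,Y)$, with nonzero linear terms in $\xi=X/z$ and $\upsilon=Y/\tilde w$. Both sums of opposite cross sides are $\preceq R\max(\xi,\upsilon)$.

If $\xi\succ R^{-3}$, then $\bar X$ is affine by (7), hence constant by (c), and $|\xi|=|R|^{-2\lambda}$. Suppose that $\xi\succ1/R$. Then $0<\lambda<\frac12$ and $\upsilon\prec\xi$. The leading term of $\Phi$ is proportional to $Xz^{-3/2}\tilde w^{-1/2}$, with frequency $-\frac12-\lambda$. Now (6) excludes $\lambda=\frac14$, and otherwise gives $32\lambda^4+32\lambda^3-2\lambda+1=0$. This has no root in $(0,\frac12)$.

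By symmetry, $\xi,\upsilon\preceq1/R$, and equality for either one implies $\tilde\omega=-\omega$. The end has type III.

**The alternating cycle** reduces to Case B. Here $I=I_0$ gives $m_1m_3=m_2m_4$, and $r_{13}^2\sim-r_{24}^2$. Take three vectors: the difference of the centres of $14$ and $23$, the difference of the centres of $12$ and $43$, and $q_{12}-q_{43}$. They are orthogonal coordinates, and each contributes $\preceq\rho^2$ to $I$. So $\rho\asymp1$.

The equation for $z_{14}\asymp1/W$ gives $r_{34}/r_{12}=\kappa+O(R^{-2})$ with $\kappa^3=m_3/m_2$. Up to errors $O(R^{-2})$, the first vector therefore satisfies the equations of Lemma 2, with
$$u=u_{12}+u_{34}=(1+\kappa^5)u_{12}\asymp1,\qquad\psi=-\Phi/2,\qquad\chi=0,\qquad\Phi=u_{13}+u_{24}.$$
The second vector behaves in the same way with $z,w$ exchanged. The solution is straight, so both have constant leading length by (c). The argument of Case B gives $\Phi_0=0$, which contradicts $r_{13}^2\sim-r_{24}^2$.

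**Case C: $\tilde z\prec Z$ and $\tilde w\prec W$.** The solution is straight and $d=1$. Apply (c) to $\tilde z/z$, $r$ and $\tilde w/Y$. This shows that $\bar Y$ is constant, that $\rho\asymp1$, and that $\theta=\tilde\omega/\omega$ is a rational number in $(0,1)$. Take $\omega=1$ and expand
$$\Phi=\Phi_0+A+B+\cdots,\qquad\Phi_0\propto(zY)^{-1/2},\quad A\propto\tilde zz^{-3/2}Y^{-1/2},\quad B\propto\tilde wz^{-1/2}Y^{-3/2}.$$

If $\Phi_0\ne0$, then (6) gives $\Delta u\sim-2\Phi_0$. So $\Delta\tilde u\sim\Phi_0$, which forces $\theta=\frac12$.

If $\Phi_0=0$, then $m_3=m_4$ and $r_{j3}\sim-r_{j4}$ for both $j$. So $\Phi$ is odd in $(\tilde z,\tilde w)$, and $A,B\ne0$. For $\theta>\frac12$ the term $A$ dominates, with $\Omega=\theta-\frac32$. For $\theta<\frac12$ the term $B$ dominates, with $\Omega=-\theta-\frac12$. With $y=2\Omega$, (6) and $U=U_0$ give respectively
$$y^4+6y^3+14y^2+6y-6=0,\qquad y^4+2y^3-2y^2-6y-2=0.$$
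Neither equation has a rational root, so again $\theta=\frac12$.

Now (8) gives $c=u^0/\omega+\tilde u^0/\tilde\omega$. For some cube root of unity $\varpi$ we have $\tilde u^0/u^0=\varpi\theta^{2/3}\Lambda_{34}/\Lambda_{12}$, and hence
$$c^2U_0=(\Lambda_{12}+\varpi\theta^{-1/3}\Lambda_{34})^2(\Lambda_{12}+\varpi\theta^{2/3}\Lambda_{34}).\tag{9}$$
If $\varpi\ne1$, the three factors have arguments of one sign and of modulus in $(0,2\pi/3)$. As $c^2U_0\geq0$, we get $\varpi=1$. The end has type II; (4) is proved in Section 3.8.

### 3.6 A triangle does not collapse

Let $\Gamma$ be the triangle $123$, with $\rho\prec1$. Then $I_{\rm in},c_\pm\prec1$. By (8), $\mu XY\to I_0$, $X'/X\to ic/I_0$ and $Y'/Y\to-ic/I_0$. Put $B=c^2/I_0\geq0$. Then
$$K_{\rm in}\to K_*=U_0-B>0.$$

At a regular end, Lemma 3(ii) applies to the leading coefficients of the triangle. At a singular end, say $z_{34}\prec Z$, we have $\hat{\mathbf z}\propto(a_1,a_2,0,0)$. In both cases $d=1$, and Lemma 1 applies.

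Take a generic orthonormal basis of the inner space. Let $p$ be the logarithmic derivative of the first coordinate of $\mathbf z_{\rm in}$, and $q$ that of the second coordinate of $\mathbf w_{\rm in}$. Then
$$K_{\rm in}-qc_+-pc_-+pqI_{\rm in}=\langle\mathbf z_{\rm in}'-p\mathbf z_{\rm in},\mathbf w_{\rm in}'-q\mathbf w_{\rm in}\rangle=0.\tag{10}$$
If $\sigma'/\sigma\preceq1$, then $p,q\preceq1$, and (10) gives $K_*=0$. So we may use the variable $t$. Write $R^2\asymp t^a$ and $\rho^2/R^2\asymp t^b$. Then $a<0<a+b$, $p\sim a/t$ and $q\sim b/t$. By (7) and (8),
$$c_+'=-B+\sum u_eY/w_e+o(1),\qquad c_-'=-B+\sum u_eX/z_e+o(1).$$

At a regular end, $c_\pm=-Bt+o(t)$ and $I_{\rm in}=-Bt^2+o(t^2)$. Then (10) gives $K_*=-B(a+b-ab)\le0$, a contradiction.

At a singular end, $I_{\rm in}\asymp\rho^2$, $c_+\sim pI_{\rm in}$ and $c_-\sim qI_{\rm in}$. Then (10) gives $a+b=2$, $c_+'\to K_*/b$ and $c_-'\to K_*/a$. Hence
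$$u_{34}\to B+K_*/b,\qquad\frac{I_0u_{34}^3}{\mu m_3^2m_4^2}\to B+K_*/a .$$
Side $34$ contributes a term $\asymp W$ to $w_{13}''$. So $W\preceq\delta^2\mathbf w_{\rm in}$, which means $a\ge-1$ and $b\le3$. Thus $I_0(B+K_*/3)^3\le\mu m_3^2m_4^2(B-K_*)$.

Since $(B-K_*)(B+K_*)^2\le(B+K_*/3)^3$, we obtain $I_0U_0^2\le\mu m_3^2m_4^2$. On the real orbit, however, Hölder's inequality for the three sides at body $4$ gives $I_0U_0^2\ge\mu m_4^2(m_1+m_2+m_3)^2$.

### 3.7 A rigidly rotating inner system

Two cases remain, both with $\rho\asymp1$ and $Y\asymp W$:

- (T) a triangle;
- (D) two pairs such that $z,\tilde z$ have proportional leading terms.

The inner distances have constant leading coefficients. This follows from (c) at a singular end, and from Lemma 3(i) or Section 3.5 at a regular end.

So the inner leading coefficients are $\bar f\zeta$ and $\eta/\bar f$, where $\zeta,\eta$ now denote constant inner vectors. They satisfy $\bar f''=-\omega^2\bar f$ and $U_0=\omega^2I_{\rm in}^0$. As $\bar Y$ is affine, (8) shows that $\bar f'/\bar f$ is rational in $\tau$. Hence $\bar f=e^{i\omega\tau}$, and then $X'Y'\prec1$.

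If $XY\prec1$, then $c^2=I_0U_0$, against (3). So $XY\asymp1$, both $\bar X$ and $\bar Y$ are constant, and $\omega=U_0/c$ is real. We normalize $\omega=1$, and divide all energies and the inner product by $U_0$.

**Regular ends in case (D).** By (c) and (6), $\Delta u,\Delta\tilde u\preceq1/R$. At that level $\Delta u+\Delta\tilde u=4(\psi+\tilde\psi)=-2\Phi$. So the term of $\Phi$ at level $1/R$ vanishes:
$$\sum\pm m_jm_k(a_j-a_k\kappa)^{-1/2}=0,\qquad\kappa=\lim\tilde z/z.\tag{11}$$
Thus $\kappa\in\mathbb C$ and $d=1$. Formula (9) applies with $\theta=1$.

For $m_1=m_2$ and $m_3=m_4$, (11) would give $1-\kappa=\pm(1+\kappa)$, which is impossible. If $r_{13}/r_{24}$ had a real limit, $\kappa$ would be positive, and exactly one of the four numbers $a_j-a_k\kappa$ would differ in sign from the others. This contradicts (11). The same holds for $r_{14}/r_{23}$. The end has type I; (4) is proved in Section 3.8.

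We now exclude all other ends. Choose $\zeta^\perp\perp\eta$ and $\eta^\perp\perp\zeta$ with $\langle\zeta^\perp,\eta^\perp\rangle=1$, and write
$$\mathbf z_{\rm in}=f(\zeta+x\zeta^\perp),\qquad\mathbf w_{\rm in}=g(\eta+y\eta^\perp),\qquad x,y\prec1.$$
For the inner sides put $\alpha_e=\zeta_e^\perp/\zeta_e$ and $\beta_e=\eta^\perp_e/\eta_e$. Let $S_{ab}=\sum u_e^0\alpha_e^a\beta_e^b$, $\nu=S_{11}$ and $S=S_{20}S_{02}$. In case (D), $\nu=S=1$. The next lemma is proved in Section 3.9.

**Lemma 4.** *Let $(e^{i\tau}\zeta,e^{-i\tau}\eta)$ be a complex relative equilibrium of three positive masses with $I>0$. Its shape is defined over $\mathbb C$, and one of the following holds.*

*(L) It is the real equilateral solution, $\nu=1$, and $S=1-3\sum m_im_j/(m_1+m_2+m_3)^2$.*

*(E) $\eta\propto\zeta$, $S=\nu^2$, and $\nu\notin[-\frac12,1)$. If $\nu=1$, then $\sum\pm m_j\zeta_j^{-1/2}\ne0$ for all signs.*

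Thus $d=1$ at a regular end of type (T). This also holds at a singular end, where $\zeta$ is explicit. By Lemma 1, a term of size $R^{-2\sigma}$ has frequency $-\sigma$.

Let $\Theta=\max u_e^3$ over the cross sides. By (7), $\mu YX''=-\Phi+O(\Theta)$ and $\mu XY''=O(\Theta)$. Insert this in $I_{\rm in}K_{\rm in}-c_+c_-=f^2g^2x'y'$, using (8). If $\Phi_{[\gamma]}$ is the term of $\Phi$ of frequency $-\gamma$, we get
$$f^2g^2x'y'=-\sum_\gamma\frac{1+\gamma}{\gamma^2}\Phi_{[\gamma]}+O(\Theta).\tag{12}$$

At a singular end the small cross differences are $\asymp xZ\succ X$, and their potentials do not cancel. So $\Phi\asymp R^{-1}x^{-1/2}$ and $x\Phi_x\sim-\Phi/2$. By (12), $\Phi\asymp xy$, so $\Phi_x\asymp y\prec1$. The inner limit is thus a relative equilibrium here too. For a triangle it has type (E), since one body is at the centre of mass.

At the level of $\max(x,y)$, with frequency $-\sigma$, the equations of motion are
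$$\big((1-\sigma)^2+\tfrac\nu2\big)x+\tfrac32S_{02}y=-2\Phi_y,\qquad\big((1+\sigma)^2+\tfrac\nu2\big)y+\tfrac32S_{20}x=-2\Phi_x,\tag{13}$$
where $\Phi_y\preceq R^{-2}\max u_e$. We shall meet the condition
$$(a+\nu/2)(b+\nu/2)=\tfrac94S\tag{14}$$
for three pairs $(a,b)$.

**Singular ends.** Since $S=\nu^2\ne0$, (13) gives $x\asymp y$, and then $\sigma=\frac15$. Equations (12) and (13) give (14) with $(a,b)=(\frac{16}{25},\frac{36}{25}-\frac4{875})$. Both roots $\nu$ lie in $(-\frac12,1)$, which is excluded.

**Regular ends in case (T).** Here $\Phi=(fY)^{-1/2}F(x)+O(R^{-3})$, where $F(x)\propto\sum\pm m_j(\zeta_j+x\zeta_j^\perp)^{-1/2}$.

*Suppose that $x,y\preceq1/R$.* Then (12) gives $F(0)=0$. Let $x_1,y_1$ be the terms of $x,y$ at level $1/R$.

If $x_1\ne0$, then (12) gives $\Phi_x=y_1/8$ at that level. So (14) holds with $(a,b)=(\frac14,\frac52)$. In type (L) this means $S=1$. In type (E) it means $\nu=1$ or $\nu=-\frac5{16}$. Lemma 4 excludes all of these.

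If $x_1=0$, then (13) gives $S=0$ or $F(0)=F'(0)=0$. The latter means that the three $\zeta_j^3$ are equal. Either way we have type (L) with three equal masses. There $F(0)=0$ implies $F'(0)=0$, and (13) gives $x,y\preceq R^{-3}$.

The leading terms of $\Phi$ are then $E_1\propto Xf^{-3/2}$ and $E_2\propto gf^{-1/2}$. They are nonzero, and $E_2/E_1\sim z^{\rm in}_jw^{\rm in}_j/(XY)$. Applying (6) to $(f,g)$ gives $\frac75E_1+3E_2=0$, so $XY$ has a negative limit. But on the real orbit, $I_0U_0^2$ exceeds the three-body minimum of $IU^2$, which is attained at the equilateral triangle. So $I_0>I^0_{\rm in}$, a contradiction.

*Suppose that $\max(x,y)\succ1/R$.* Then (13) is homogeneous. If $x\not\asymp y$, then $S=0$ and $(1\pm\sigma)^2=-\nu/2$, which Lemma 4 excludes. So $x\asymp y$, and (12) gives $F(0)\ne0$ and $\sigma=\frac14$. Thus (14) holds with $(a,b)=(\frac9{16},\frac{25}{16})$. In type (E), both roots again lie in $(-\frac12,1)$.

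In type (L), with total mass one, we get $\sum m_im_j=5/576$. We need the next order. Choose phases so that $S_{20}=S_{02}=S_0=\sqrt{561}/24$. Write $x=x_1+x_2+\cdots$, $y=y_1+y_2+\cdots$ and $\Phi=\Phi_2+\Phi_3+\cdots$ in powers of $s^{1/2}$. No intermediate exponent occurs, as the only other positive free value of $\sigma$ is $\sqrt{15}/4$.

We have $y_1=-\kappa x_1$ with $\kappa^2=17/33$, and $\Phi_3=\Phi_2x_1F'(0)/F(0)$. By (12),
$$\Phi_2=x_1y_1/96,\qquad x_1y_2+x_2y_1=\tfrac{224}9\Phi_3.$$
The pair $(x_2,y_2)$ solves (13) with $\sigma=\frac12$ and with $\Phi$ replaced by $\Phi+V$. Here
$$V=-\tfrac1{16}(5S_{30}x^3+3S_{21}x^2y+3S_{12}xy^2+5S_{03}y^3)$$
is the cubic part of the inner potential. Hence $x_1y_2+x_2y_1=\frac{32}{33}(29\Phi_3+29x_1V_x+77y_1V_y)$. Comparing the two expressions,
$$-\kappa F'(0)/F(0)=\tfrac95\big(435S_{30}-405\kappa S_{21}+549\kappa^2S_{12}-1155\kappa^3S_{03}\big).\tag{15}$$

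For the equilateral triangle, $\beta_e=\alpha_e^*$ (complex conjugate) and $\alpha_e=C(v_e-\lambda)$. Here the $v_e$ are the cube roots of a number $T$ of modulus one, $\lambda=\sum u_e^0v_e$, and $C>0$. Then
$$\alpha^2=S_0+CT\beta-2C\lambda\alpha,\qquad\alpha\beta=1-C\lambda\beta-C\lambda^*\alpha.$$
Taking moments gives $S_{30}=C(T-2\lambda S_0)$, $S_{21}=-C(\lambda+\lambda^*S_0)$ and $TS_0=\lambda-\lambda^*S_0$. So $|\operatorname{Re}T|<0.014$, the numbers $\operatorname{Im}S_{30}$ and $\operatorname{Im}S_{21}$ have opposite signs, and $|\operatorname{Im}S_{30}|>0.019C$.

Thus (15) gives $|F'(0)/F(0)|>40C$. On the other hand, $|\zeta_j^\perp/\zeta_j|\le2C$, and one mass exceeds $0.99$, so that its term dominates $F$. Hence $|F'(0)/F(0)|<2C$, a contradiction.

### 3.8 Higher orders at ends of types I and II

Take $\omega=1$ and let $\vartheta=s\partial_s$. For a pair of frequency $\omega_0\in\{1,\frac12\}$, let $Q$ and $G$ be its distance and its angular momentum, each divided by its limit. Its equations are
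$$\vartheta G=\frac{2\omega_0(\chi-\psi)}{u^0},\qquad-\frac{\vartheta^2Q}{4\omega_0^2}=\frac{G^2}{Q^3}-\frac1{Q^2}+\frac{\psi+\chi}{u^0Q},\qquad\vartheta\log\frac zQ=-\frac{2\omega_0G}{Q^2}.\tag{16}$$
The only positive exponent of the linearized homogeneous system is $2\omega_0$, so only integer powers of $s$ occur. A subscript $n$ on $Q,\Phi,\psi,\chi$ denotes the term in $s^n$.

**Proof of (4).** In type I, (16) gives $Q_1=-4\psi_1/u^0$, and the first relative correction of $z$ is $4Q_1$. The same holds for the second pair. Hence $\Phi_1=0$ and $\Phi_2=-u^0Q_1^2-\tilde u^0\tilde Q_1^2$. So $U=U_0$ gives $u^0Q_n+\tilde u^0\tilde Q_n=0$ for $n=1,2$.

In type II, let $\phi,A,B$ now denote the leading terms of $\Phi_0,A,B$. They have orders $1,2,2$ in $s$, and may vanish. Put $p=\phi/u^0$ and $q=\phi/\tilde u^0$. At first order, $Q_1=2p$ and $\tilde Q_1=-q$. The relative corrections of $z,w,\tilde z,\tilde w$ are $8p,-4p,-3q,q$.

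At second order, (16) is solvable for the fast pair only if $3A+B=0$. The slow pair gives $\tilde Q_2=2A/\tilde u^0-q^2$. Then $U=U_0$ gives $Q_2=2pq-4A/u^0$. So $u^0Q_n+2\tilde u^0\tilde Q_n=0$ for $n=1,2$. Up to Lemma 4, this completes the proof of Theorem 2. ∎

**Proof of Proposition 2.** We continue the recursion (7), (16). Additional forcing terms of orders three and four change $u+\Phi_0$ (at fixed $Y$) and $\tilde u$ respectively by
$$-\tfrac4{15}(\psi_3-7\chi_3)+\tfrac23\chi_4+p\big(\tfrac83\psi_3-12\chi_3\big),\qquad\tfrac1{24}(\tilde\psi_3+5\tilde\chi_3)+\tfrac1{30}\big(\tilde\psi_4+3\tilde\chi_4+q(\tilde\psi_3+21\tilde\chi_3)\big).\tag{17}$$

Let $E_1,\dots,E_5$ be the monomials of order three in $\Phi$. They are proportional to $(zY)^{-1/2}$ times $X/z$, $\,w/Y$, $\,\tilde z^2/z^2$, $\,\tilde z\tilde w/(zY)$ and $\tilde w^2/Y^2$. The first relative corrections of $X$ and $Y$ are $4\phi/(\mu XY)$ and $-8E_1/(9\mu XY)$. The relative corrections of $z,w,\tilde z,\tilde w$ linear in $A$ are $-12A/u^0$, $4A/u^0$, $5A/\tilde u^0$ and $-A/\tilde u^0$.

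At order three, $U=U_0$ becomes
$$\tfrac75E_1+3E_2+\tfrac74E_3+\tfrac{33}{20}E_4+\tfrac{31}{20}E_5+(2p+q)\big(\tfrac32(4p+3q)\phi-\tfrac{78}5A\big)=0.\tag{18}$$
If $m_3=m_4$ and $r_{j3}\sim r_{j4}$ for both $j$, then $A=0$, and order four gives
$$\begin{aligned}&\Big(16p-\frac{40\phi}{9\mu XY}\Big)E_1+\tfrac{80}3pE_2+\big(28p+\tfrac{19}3q\big)E_3+\big(\tfrac{88}5p+\tfrac{23}{15}q\big)E_4\\&\qquad+\big(\tfrac{92}{15}p-\tfrac{19}5q\big)E_5+\phi\big(\tfrac{224}3p^3+64p^2q-8pq^2-\tfrac{32}3q^3\big)=0.\end{aligned}\tag{19}$$
The coefficients can be checked through the Lagrange–Jacobi identity, which reads $U_n=-n^2I_n/8$.

Normalize $m_3=m_4=1$ and $r^0=1$, and drop the superscripts on limits. Then
$$u=x^2,\qquad\tilde r^3=4/x,\qquad\mu=\frac{2x}{1+x},\qquad\kappa:=\frac u{\tilde u}\in[1.587,1.668].$$
On the real orbit, $I_0U_0^2\ge(\sum m_im_j)^3/M\ge54$. Since $U_0<1.7$ and $I_{\rm in}<1.8$, we get $XY>16$.

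Put $T=2/(zY)$, $\alpha=\tilde z/z$ and $\beta=\tilde w/(2Y)$, so that $\alpha\beta\sim\tilde r^2T/4$. Then
$$\Phi=x\sqrt T\sum_{j,k=\pm1}\epsilon_{jk}\,(1-jk\alpha+jXYT)^{-1/2}(1-k\beta+jr^2T/4)^{-1/2},\qquad\epsilon_{jk}^2=j.$$
There are three patterns of signs.

*(i) $\epsilon_{j,1}=\epsilon_{j,-1}$ for exactly one $j$.* Since $B=-3A$, the ratio $\beta/\alpha$ is real, and $A/T$ is purely imaginary and nonzero. Divide (18) by $\phi T$. Every term is then real except the one containing $A$, a contradiction.

*(ii) $\epsilon_{j,1}=-\epsilon_{j,-1}$ for both $j$.* Here $\phi=0$. Up to the choice of $i$, we have $\beta=3i\alpha$ and $A^2=-x^2\tilde r^2T^2/6$. By (17), a monomial of order four with exponents $n_1,n_2,n_3$ in $w,\tilde z,\tilde w$ enters $U$ with weight $1+\frac23n_1+\frac1{30}(n_2+3n_3)$. The terms quadratic in $A$ contribute $\frac{77}5(2/u+1/\tilde u)A^2$. So order four gives
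$$\tfrac{16}5XY+\tfrac{11}5+\tfrac{343}{240}\tilde r^2=\pm\tfrac{77}5\Big(\frac2{x^2}+\tilde r\Big)\frac{x\tilde r}{\sqrt6}.$$
The right side is less than $37$. Hence $XY<12$, a contradiction.

*(iii) $\epsilon_{j,1}=\epsilon_{j,-1}$ for both $j$.* Up to the choice of $i$, we have $p^2=8iT/x^2$. Put $e_n=E_n/(iT\phi)$. Then
$$e_1=XY/2>0,\qquad e_2=\tfrac18,\qquad e_4=-\tilde r^2/16,\qquad e_3e_5<0.$$
Equations (18) and (19) become
$$1.4e_1+1.75e_3+1.55e_5=-C_3,\qquad16e_1+c_3e_3+c_5e_5=-C_4,$$
with $350<C_3<400$, $800<C_4<910$, $38<c_3<39$ and $|c_5|<0.21$. So $e_3,e_5$ are real, and they have opposite signs. Eliminate the negative one by the first equation. The left side of the second is then greater than $-55$ if $e_3>0$, and less than $-7600$ if $e_5>0$. Both are impossible. ∎

### 3.9 Complex relative equilibria of three bodies

**Proof of Lemma 4.** Normalize the total mass to one. The force matrix has eigenvalues $1$ and $\nu$. If $\zeta,\eta$ are independent, it is the identity.

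Suppose that it is the identity, so that $r_e^3=1$ for all sides. As $U=I>0$, there are two possibilities.

- All $r_e=1$. This is type (L), and $S$ follows from the formula for $\alpha_e$ in Section 3.7.
- The $r_e$ are the three cube roots of unity with, say, $m_1<m_2=m_3$. Then $\eta\propto\zeta$, and $\zeta$ is an equilateral triangle in $\mathbb C$. Here $|\zeta_1|>|\zeta_2|=|\zeta_3|$, and the angle between $\zeta_2$ and $\zeta_3$ exceeds $2\pi/3$. So $m_2|\zeta_2^{-1/2}\pm\zeta_3^{-1/2}|>m_1|\zeta_1|^{-1/2}$.

Now let $\eta=\zeta$, so that $S=\nu^2$. For cyclic $(i,j,k)$ put $d_k=\zeta_i-\zeta_j$ and $r_k=\epsilon_kd_k$ with $\epsilon_k=\pm1$. Let $\Pi=d_1d_2d_3$. The spectral decomposition of the force matrix gives
$$r_k^{-3}=1+(1-\nu)m_kd_id_j/I.\tag{20}$$
We may assume $\nu\ne1$. From (20) and the trace we obtain
$$\epsilon_kd_k^{-2}-d_k=Cm_k,\qquad C=\sum\epsilon_kd_k^{-2}=\frac{(1-\nu)\Pi}I,\qquad\nu C\Pi^3=-\epsilon_1\epsilon_2\epsilon_3\sum\epsilon_kd_k^4.\tag{21}$$
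The first relations give a quintic equation for the shape, so the shape is defined over $\mathbb C$. Suppose that $\nu\in[-\frac12,1)$.

*Equal signs.* We may take all $\epsilon_k=1$. Then $\nu=-2/\Pi$, so $|\Pi|>2$, and $C=(\sum d_id_j)^2/\Pi^2$ is real. Each $d_k$ solves $d^3+Cm_kd^2=1$.

If $C<0$, this cubic has one positive root and two nonreal roots of modulus less than one. As $\sum d_k=0$, two of the $d_k$ are nonreal, and $|\Pi|<2$.

If $C>0$, the $d_k$ are the roots of a real cubic, and one of them satisfies $0<d_3<1$. If $d_1,d_2$ are real, then $\Pi<1$. If they are conjugate, then $m_1=m_2$, and (21) gives $\Pi=d_3^{3/2}<1$. All these cases are contradictory.

*Unequal signs.* Say $r_3=r_1+r_2$. Put $p=r_1r_2/r_3^2$, $y=(r_2-r_1)/r_3$, $P=1-2p-p^2$ and $m=m_3$. Then $y^2=1-4p$, and (21) gives
$$mP=p^2(r_3^3-1),\quad(m_1-m_2)P=y(1+p^2r_3^3),\quad\nu r_3^3P=2(2-p),\quad IP=-(1-\nu)p^3r_3^5.\tag{22}$$

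If $p\le\frac14$ is real, then $\zeta$ is real. By (20), the longest side has $r^{-3}>1$ and the two others have $r<0$. So the signs are equal after all.

If $p>\frac14$ is real, then $y$ is imaginary and $r_3^3$ is real. So $r_3^3=-p^{-2}$ and $P<0$. Then $I>0$ gives $r_3^2<0$, which is impossible.

So $p$ is not real, and $\nu\ne0$. Put $x=\operatorname{Re}p$, $n=|p|^2$ and $H=(1+|1-4p|)/4$, so that $H^2-H/2=n-x/2$. The number $m_1-m_2=y\,(2(1-p)/P-(1-m))$ is real. This condition, and the first and third equations of (22), read
$$(1-m)|P|^2=2H(n-2x-1)+6n-4x+2,\tag{23}$$
$$mP^2=p^2\big(2(2-p)/\nu-P\big),\tag{24}$$
where $|P|^2=n^2+4xn+6n-4x^2-4x+1$.

Let $0<\nu<1$, and put $e=2/\nu-2>0$. Factor the quartic (24) as $(p^2-2xp+n)((1-m)p^2+bp-m/n)$. Then
$$2x(1-m)=e+4m+b,\qquad n(1-m)-2xb-m/n=3+2e-2m,\qquad bn=m(4-2x/n).$$
If $b<0$, then $2n<x<\frac12$, and the left side of the middle equation is less than $\frac14+e$. So $b\ge0$. This gives $x>0$, $n>3$ and $(1-m)(x+2)>2$. But by (23),
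$$\big(1-\tfrac12(1-m)(x+2)\big)|P|^2=(n-2x-1)\big(n+3x+1-(x+2)H\big)+4x^2+4x .$$
The second factor on the right equals both $n+1-2H+x(3-H)$ and $(H-2)(H-\frac12)+x(\frac72-H)$. It is nonnegative, because $x\le H\le(n+1)/2$. If $n<2x+1$, it is at most $2+3x-x^2\le\frac{17}4$, and $n-2x-1>2-2x$. In all cases the right side is positive, a contradiction.

Let $-\frac12\le\nu<0$. Then (24) has a real root greater than $1$ and a real root less than $-6$. The reciprocals of its four roots have sum $4$, and their second symmetric function is at least $9/m+2$. Hence $3n<2x<\frac{25}6n$ and $n<m/8$. It follows that $2H<1+n$ and $|P|^2>0.55$. Now (23) gives $m|P|^2<2x$, so $m<7.6n$, a contradiction. ∎

## 4 Concluding remarks

We have proved Saari's conjecture for four bodies in the plane, with no restriction on the positive masses or on the angular momentum. The choice of valuation and time scale in Proposition 1 ties every scale of the configuration to the largest one, which keeps the classification finite. The resonant ends of types I and II are not excluded one by one. They are removed together by the third-order vanishing (4), with a separate argument when the masses are equal in pairs.

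The real origin of the orbit enters through the reality of its constants, the inequality $c^2<I_0U_0$, and the positivity of its distances. Proposition 1 holds for any number of bodies in the plane, but the classification of ends is specific to four. The spatial four-body problem and the case $N\ge5$ are not settled here.
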